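\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\ff}{\mathbb{F}_p}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fan}{\mathfrak{f}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\goes}{\rightsquigarrow}

\title{Symplectic Triangulations of Closed Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed symplectic manifold, of any dimension, has a triangulation which is smooth on closed simplices and in which the symplectic form is constant on each simplex. This answers, for closed manifolds, the triangulation question posed by Bertelson and Distexhe. The first stage of the proof constructs a formal triangulation by homotopy theory. The second is an $h$-principle which turns it into a genuine one.
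\end{abstract}

\section{Introduction}

Piecewise linear (PL) versions of symplectic geometry have received growing attention, following a proposal of Eliashberg to develop a PL symplectic topology (see \cite{BD}). Approximations by PL objects are available for compactly supported Hamiltonian diffeomorphisms of $\rr^{2n}$ \cite{Gratza}, for isotropic tori \cite{JRT,Rollin}, and for symplectic forms \cite{BD}. These results leave open whether a smooth symplectic manifold is \emph{exactly} a PL one, that is, whether it has a smooth triangulation in which the form is constant on each simplex. Bertelson and Distexhe \cite{BD}, who posed the question in this form, proved the analogous statement for volume forms. This covers surfaces and their products, and we know of no further general case in the literature.

We show that the answer is positive for all closed symplectic manifolds (Theorem~\ref{thm:main}). The PL manifold that we obtain also has PL Darboux charts.

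The classical approach starts from a Whitehead triangulation \cite{Whitehead}, replaces the form by a piecewise constant interpolant, and tries to remove the error by Moser's method. As explained in \cite{BD}, this breaks down because the Moser vector field is multivalued along the skeleton. We do not fix a triangulation in advance. We work instead with \emph{families} of charts, whose inverses are smooth on fixed flat reference simplices and are defined only implicitly, and we proceed in two stages.

In the first stage we attach a germ of a PL structure to every point of the manifold, with no requirement that the germs at nearby points agree. The existence of such a \emph{formal triangulation} is a lifting problem in homotopy theory. With finite coefficients it is solved by flat linear bundles, by theorems of Karoubi \cite{Karoubi} and Schlichting \cite{Schlichting}. Flat bundles have no real Pontryagin classes, and these are supplied by Thompson's group acting on the plane, through a theorem of Ghys and Sergiescu \cite{GS}.

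In the second stage we make the germs agree. An explicit cut-off formula removes the dependence on the base point outside a union of small holes. Each hole is then filled by a sequence of PL shears, placed in disjoint collars.

Several ideas are borrowed. Formal triangulations are a variant of Haefliger structures \cite{Haefliger}, and the removal of parameters is modelled on Gromov's flexibility theorem and on holonomic approximation \cite{Gromov,EM}. Fragmentation, and the plan of first creating holes and then filling them, come from Thurston's work on foliations \cite{Thurston}. Approximation of symplectic maps by products of shears is due to Turaev \cite{Turaev}. The cone maps used below act on rays as $C^1$ piecewise projective maps, whose classifying spaces were studied by Greenberg \cite{Greenberg}.

The paper is arranged as follows. Section~\ref{sec:prelim} states the problem and the results that we quote. Formal triangulations are constructed in Section~\ref{sec:formal}. Section~\ref{sec:ops} introduces two operations on families, and Section~\ref{sec:collar} treats transitions across collars. These are combined in Section~\ref{sec:main} to prove the main theorem, and Section~\ref{sec:concl} contains some final comments.

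\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$. We embed it in $(1,\infty)^m\subset\rr^m$ and measure distances and lengths in $\rr^m$. On $\rr^{2n}$ we use $\omega_0=\sum dq_i\wedge dp_i$ and its primitive $\alpha_0=\frac12\sum(q_i\,dp_i-p_i\,dq_i)$. Hamiltonian vector fields are defined by $\iota_{X_H}\omega=dH$. \emph{Near} a set means on an open neighbourhood of it. We write $G^\delta$ for a Lie group with the discrete topology. Standard symplectic facts can be found in \cite{MS}.

\subsection{The triangulation problem}

\begin{definition}[Symplectic triangulation]
A \emph{symplectic triangulation} of $M$ is a finite simplicial complex $\mathcal T$ with a homeomorphism $h:|\mathcal T|\to M$ such that, for every closed simplex $\sigma$, the restriction $h|_\sigma$ is a smooth embedding and $(h|_\sigma)^*\omega$ is constant.
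\end{definition}

Let $\Lambda$ be a manifold of parameters. A continuous map on an open subset of $\Lambda\times\rr^{2n}$ is \emph{piecewise smooth} if, locally, it is smooth on $\Lambda\times\sigma$ for every closed simplex $\sigma$ of a triangulation of $\rr^{2n}$. It is essential that this triangulation does not depend on the parameter.

\begin{definition}[PL atlas]
Let $E$ be an open subset of $\Lambda\times M$, or of a symplectic vector bundle of rank $2n$ over $\Lambda$. A \emph{chart} is a continuous map $f$ from an open subset of $E$ to $\rr^{2n}$ with the following property. Together with the projection to $\Lambda$, it is a local homeomorphism to $\Lambda\times\rr^{2n}$, and its local inverses $h(\lambda,z)$ are piecewise smooth and symplectic in $z$ on each simplex. A \emph{PL atlas} is a maximal collection of charts covering $E$, any two of which differ locally by a PL homeomorphism independent of $\lambda$. When $\Lambda$ is a point, we speak of a \emph{PL structure}.
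\end{definition}

\begin{lemma}[From atlases to triangulations]\label{lem:atlas}
If $M$ has a PL structure, then it has a symplectic triangulation.
\end{lemma}
\begin{proof}
A compact manifold with PL transition maps is PL homeomorphic to a finite complex \cite[Section 3.10]{ThurstonBook}. After subdivision, each simplex is sent affinely by some chart into a simplex on which the inverse of that chart is smooth and symplectic.
\end{proof}

\subsection{Families}

Given a PL atlas, a differential form on $E$ is \emph{piecewise smooth} if, in the charts, it is smooth on each $\Lambda\times\sigma$ and its restrictions to common faces agree. Such forms satisfy the Poincar\'e lemma and admit partitions of unity, so they compute real cohomology, as in \cite{Sullivan}. The forms $f^*\omega_0$ glue to a closed piecewise smooth form $\varpi$ on $E$.

\begin{definition}[Family]
Let $E\subset\rr^d\times M$ be open. A \emph{family} on $E$ is a PL atlas together with a piecewise smooth form $K=\sum_aK_a\,d\lambda_a$ such that
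\begin{equation}\label{eq:family}
\varpi=\omega+dK .
\end{equation}
The \emph{speed} of the parameter $\lambda_a$ is $\sup|X_{K_a}|$.
\end{definition}

Families can be pulled back by smooth maps of the parameters, and in particular restricted to slices. We write points of $E$ as $(\lambda,y)$.

\begin{lemma}[Properties of families]\label{lem:family}
\leavevmode
\begin{enumerate}
\item[(i)] If a PL atlas has connected, simply connected fibres and $\varpi-\omega$ is exact, then $K$ exists. It is unique up to a closed form pulled back from the parameters.
\item[(ii)] The functions $K_a$ are locally Lipschitz and $C^1$ in $y$. The fields $X_{K_a}$ are locally Lipschitz, and $\partial_ah=X_{K_a}$.
\item[(iii)] Where $K_a$ vanishes identically, the charts and all $K_b$ are locally independent of $\lambda_a$.
\item[(iv)] If a chart is smooth on a slice $\{\lambda_b=\mathrm{const}\}$, then so is $K_a$ for every $a\ne b$.
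\end{enumerate}
\end{lemma}
\begin{proof}
Write $\varpi-\omega=d\alpha$, so that $\alpha$ is closed on the fibres. For $\lambda$ in a small open set, integrate $\alpha$ along the fibres from $h(\lambda,z_0)$, with $z_0$ fixed. Patch the resulting piecewise smooth functions by a partition of unity in $\lambda$, and subtract the differential of the result from $\alpha$. This gives $K$. The difference of two choices is closed and vanishes on the fibres, which proves (i).

In the coordinates $(\lambda,z)$, equation \eqref{eq:family} reads $h^*(\omega+dK)=\omega_0$. Evaluating it on $\partial_a$ and a $z$-direction gives $\partial_ah=X_{K_a}$ on each simplex. A chart is locally a continuous selection from finitely many smooth maps, and hence locally Lipschitz. So $K_a$ and $\partial_ah$ are locally Lipschitz on $E$, and (ii) follows. Evaluating on $\partial_a$ and $\partial_b$ gives
\[
\omega(\partial_ah,\partial_bh)+\partial_a(K_b\circ h)-\partial_b(K_a\circ h)=0,
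\]
which together with (ii) yields (iii). For (iv), the field $X_{K_a}$ is smooth on the slice by (ii), and $K_a(\lambda,h(\lambda,z_0))$ is smooth in $\lambda$.
\end{proof}

When there is only one parameter, \eqref{eq:family} is equivalent to the identity in (ii).

\subsection{Results from topology}

We rely on three known theorems. Recall that $B\Sp(2n,\rr)\simeq BU(n)$.

\begin{theorem}[Homology of the discrete symplectic group]\label{thm:KS}
For every prime $p$, the map $H_k(B\Sp(2n,\rr)^\delta;\ff)\to H_k(BU(n);\ff)$ is an isomorphism for $k\le 2n$.
\end{theorem}

This combines two results. Karoubi \cite{Karoubi}, building on Suslin \cite{Suslin}, proved that $B\Sp(\infty,\rr)^\delta\to BU$ is an isomorphism on $\ff$-homology. Schlichting \cite{Schlichting} proved that $H_k(\Sp(2n,R);\zz)\to H_k(\Sp(2n+2,R);\zz)$ is an isomorphism for $k\le2n$, for every commutative local ring $R$ with infinite residue field. Finally, $BU(n)\to BU$ is a homology isomorphism in degrees at most $2n+1$.

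Let $T$ be the group of homeomorphisms of $\rr^2$ which agree with an element of $\SL(2,\zz)$ on each of finitely many rational cones. Its action on the circle of rays is conjugate to the standard action of Thompson's group \cite{Usnich}, and $T$ is simple \cite{CFP}. Let $LS^3$ be the free loop space of $S^3$, and put $\mathcal L=ES^1\times_{S^1}LS^3$.

\begin{theorem}[Ghys--Sergiescu \cite{GS}]\label{thm:GS}
There is an integral homology isomorphism $BT\to\mathcal L$ whose composite with the projection $\mathcal L\to BS^1=\CP$ classifies the Euler class of the action on the circle.
\end{theorem}

For a presheaf of groupoids $\mathcal M$ on smooth manifolds, let $|\mathcal M|$ be the realisation of $[k]\mapsto\mathcal M(\mathbb A^k)$, where $\mathbb A^k=\{x\in\rr^{k+1}:\sum x_i=1\}$. This construction commutes with finite products, and takes quotients by discrete groups to homotopy orbits. Two objects over $\Lambda$ are \emph{concordant} if they are slices of one object over $\Lambda\times\rr$.

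\begin{theorem}[Representability \cite{BBP}]\label{thm:BBP}
If $\mathcal M$ is a stack, then concordance classes in $\mathcal M(\Lambda)$ correspond naturally to homotopy classes of maps $\Lambda\to|\mathcal M|$.
\end{theorem}

\section{Formal triangulations}\label{sec:formal}

\subsection{The classifying space}

A \emph{fan} is a subdivision of $\rr^2$ into finitely many cones of angle less than $\pi$. Let $\Gamma$ be the group of \emph{cone maps}, that is, homeomorphisms of $\rr^2$ which are linear with determinant one on the cones of some fan. Let $\Gamma_\fan$ be the set of those which are linear on the cones of a given fan $\fan$.

Suppose that $\fan$ has an odd number of rays, spanned by $v_1,\dots,v_k$ in cyclic order. For $g\in\Gamma_\fan$, let $\phi_i\in(0,\pi)$ be the angle from $gv_i$ to $gv_{i+1}$. The only constraints are
\[
\sum_i\phi_i=2\pi,\qquad |gv_i|\,|gv_{i+1}|\sin\phi_i=\det(v_i,v_{i+1}).
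\]
Since $k$ is odd, the angles determine the lengths uniquely and smoothly. Thus $\Gamma_\fan$ is a connected manifold, and its quotient $\SO(2)\backslash\Gamma_\fan$ is a convex set. Any two fans have an odd common refinement, and the inclusions given by refinement are smooth.

\begin{definition}[Formal triangulation]
A \emph{formal triangulation} of rank $n$ over $\Lambda$ is a symplectic vector bundle $V\to\Lambda$ of rank $2n$ with the germ of a PL atlas along its zero section. We require that near each point of the zero section some chart has an inverse of the form
\begin{equation}\label{eq:model}
h(\lambda,z)=L(\lambda)\big(g_1(\lambda)z_1,\dots,g_n(\lambda)z_n\big)+b(\lambda),\qquad z_i\in\rr^2 .
\end{equation}
Here $L$ is a local symplectic trivialisation, $b$ is a smooth local section, and each $g_i$ is a smooth map to some $\Gamma_\fan$.
\end{definition}

Formal triangulations of rank $n$ form a stack $\mathcal M_n$, and we put $Y_n=|\mathcal M_n|$. The form $\varpi$ defines a class $\kappa\in H^2(\Lambda;\rr)$, which is natural under pull-back. A real cohomology class is the same as a compatible choice of classes on finite subcomplexes, and each finite complex is homotopy equivalent to a manifold. So Theorem~\ref{thm:BBP} gives a universal class $\kappa$ on $Y_n$, and we obtain a map
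\[
(V,\kappa):Y_n\longrightarrow B:=BU(n)\times K(\rr,2).
\]
We shall use three constructions.

\paragraph{Flat bundles.} A smooth map $\sigma:\Lambda\to\rr^{2n}$ defines a formal triangulation of the trivial bundle by $h(\lambda,z)=z-\sigma(\lambda)$, with $\kappa=[\sigma^*\omega_0]$. This is equivariant under the affine symplectic group, so it gives a map from the classifying space of that discrete group to $Y_n$. Its restriction to $B\Sp(2n,\rr)^\delta$ is the case $\sigma=0$, and there $\kappa=0$.

\paragraph{Cone maps.} A smooth map $\Lambda\to\SO(2)\backslash\Gamma_\fan$ defines a plane bundle with a formal triangulation of rank one, given by $h(\lambda,z)=g(\lambda)z$ for any local lift $g$. Precomposition with an element of $\Gamma$ does not change the atlas. The presheaf of such maps, for all odd fans, is a filtered union of presheaves represented by convex sets, so its realisation is contractible. Passing to homotopy orbits gives a map $B\Gamma\to Y_1$.

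On $B\Gamma$ the class $c_1(V)$ is the Euler class of the action on rays. Moreover $\kappa=0$, since cone maps preserve $\alpha_0$. The coset of the identity is fixed by rotations, so on $B\SO(2)^\delta$ this map agrees with the flat one.

\paragraph{Sums.} Products of charts define a sum $\mathcal M_1^n\to\mathcal M_n$, under which the classes $\kappa$ add. Permuting the factors is a linear symplectic change of chart. Hence we obtain a map $(Y_1^n)_{hS_n}\to Y_n$ from the homotopy orbits of the symmetric group.

\subsection{The planar case}

Let $P$ be a simply connected Moore space with $H_2(P;\zz)=\rr$, and put $X=\CP\vee P$. Let $\xi$ be the complex line bundle on $X$ which is universal on $\CP$ and trivial on $P$. Let $\iota\in H^2(X;\rr)$ be zero on $\CP$ and the identity on $H_2(P;\zz)$. The group $C_N$ of rotations of order dividing $N$ gives a map $BC_N\to\CP\subset X$.

\begin{lemma}[Planar formal triangulations]\label{lem:planar}
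For every $N\ge3$ there is a map $j_N:X\to Y_1$ with $j_N^*V\cong\xi$ and $j_N^*\kappa=\iota$, whose restriction to $BC_N$ is homotopic to the flat map.
\end{lemma}
\begin{proof}
We first show that $T$ and the translation group have trivial image in $\pi_1(Y_1)$. Put $\gamma^a(q,p)=(q+a\max(p,0),p)$. The loop of $\gamma^1\in T$ is represented by the formal triangulation $h(s,z)=\gamma^{a(s)}z$ over $[0,1]$, where $a$ goes from $0$ to $1$ and the ends are glued by $\gamma^1$. The formula
\[
h(s,u,z)=\gamma^{a(s)}z+(0,u)
\]
defines a concordance with parameter $u$. At $u=1$ only the germ at $z=(0,-1)$ matters, and there all $\gamma^a$ are the identity. So this loop is trivial. As $T$ is simple, all of $T$ has trivial image.

The kernel of $\Gamma\to\pi_1(Y_1)$ is normal and contains $\SL(2,\zz)$, so it contains $\SL(2,\rr)$. The loop of a linear map can be represented by a path of linear maps, and is then the flat loop with that holonomy. Since $\SL(2,\rr)$ normally generates the affine group, all flat loops are trivial too.

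It follows that $BT\to Y_1$ extends over the plus construction $BT^+$. The space $\mathcal L$ is simply connected, so Theorem~\ref{thm:GS} gives $BT^+\simeq\mathcal L$. On $\mathcal L$ we have $\kappa=0$, and $V$ is classified by the projection to $\CP$. A constant loop defines a section of this projection. We let $j_N$ on $\CP$ be the composite of this section with $\mathcal L\to Y_1$.

Choose a fan with $N$ rays spanned by integer vectors with $\det(v_i,v_{i+1})=1$. The cone map $v_i\mapsto v_{i+1}$ lies in $T$. It is conjugate in $\Gamma$ to the rotation by $2\pi/N$, by a cone map sending the $v_i$ to the vertices of a regular polygon. So we have a map $BC_N\to BT\to\mathcal L$ which lifts the standard map to $\CP$, and whose composite to $Y_1$ is homotopic to the flat map. Lifts of the standard map correspond to maps from the circle bundle $EC_N\times_{C_N}S^1\simeq S^1$ to $S^3$. These are all homotopic, so this lift is homotopic to the one given by the section.

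Finally, the flat map $B(\rr^2)^\delta\to Y_1$ lifts to the universal cover of $Y_1$. By the Hurewicz theorem we obtain a homomorphism
\[
\rr\longrightarrow\Lambda^2_\zz\,\rr^2=H_2((\rr^2)^\delta;\zz)\longrightarrow\pi_2(Y_1),\qquad r\mapsto e_1\wedge re_2 .
\]
The class $\kappa$ takes the value $\omega_0(e_1,re_2)=r$ on the image of $r$. We let $j_N$ on $P$ be any map realising this homomorphism. The bundle $j_N^*V$ is trivial on $P$, since $H^2(P;\zz)=\mathrm{Hom}(\rr,\zz)=0$.
\end{proof}

\subsection{The general case}

Put $G=\Sp(2n,\rr)$ and $W=(X^n)_{hS_n}$. The monomial matrices give an inclusion $C_N\wr S_n\subset U(n)\subset G$. Let $Z_N$ be the homotopy pushout of
\[
BG^\delta\longleftarrow B(C_N\wr S_n)=(BC_N^n)_{hS_n}\longrightarrow W .
\]
Let $Z$ be the homotopy colimit of the $Z_N$ for $N=k!$. It is the same pushout with $C_\infty=\qq/\zz$ in place of $C_N$.

There is a map $\zeta:Z\to B$ defined as follows. On $BG^\delta$ it is given by the flat bundle and the zero class. On $W$ it is given by the sum of the $n$ copies of $\xi$ and the sum of the $n$ copies of $\iota$. These are glued by identifying $\xi$ over $BC_\infty$ with the flat line bundle.

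\begin{lemma}[Lifting]\label{lem:lift}
Every map from a CW complex of dimension at most $2n$ to $B$ lifts to $Z$ up to homotopy.
\end{lemma}
\begin{proof}
By van Kampen's theorem, $\pi_1(Z)$ is the quotient of $G$ by the normal closure of $C_\infty^n$. It is trivial, since proper normal subgroups of $G$ are central. The homotopy fibre $F$ of $\zeta$ is therefore connected. The group $\pi_1(F)$ acts on $F$ by based maps homotopic to the identity, because this action factors through $\pi_1(Z)$.

Fix a prime $p$. The spaces $P$ and $K(\rr,2)$ are $\ff$-acyclic, and $BC_\infty\to\CP$ is an $\ff$-homology isomorphism. Hence so are $B(C_\infty\wr S_n)\to W$ and $BG^\delta\to Z$. Since $BU(n)$ has no odd homology, Theorem~\ref{thm:KS} gives $H_k(B,Z;\ff)=0$ for $k\le2n+1$. By the Serre spectral sequence, $\tilde H_k(F;\ff)=0$ for $k\le2n$.

We deduce by induction that $\pi_k(F)$ is a $\qq$-vector space for $k\le2n-1$. If this holds below degree $k$, then the corresponding Postnikov section is $\ff$-acyclic. The $(k-1)$-connected cover of $F$ then has the same $\ff$-homology as $F$. Its vanishing in degrees $k$ and $k+1$ shows that multiplication by $p$ on $\pi_k(F)$ is bijective.

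Next put $H=\tilde H_*(X;\qq)$, which lies in positive even degrees. The Pontryagin ring $H_*(BU\times K(\rr,2);\qq)$ is the symmetric algebra on $H$, and
\[
H_*(W;\qq)=\mathrm{Sym}^n(\qq\oplus H)=\bigoplus_{j\le n}\mathrm{Sym}^jH
\]
maps into it by the natural inclusion. This is an isomorphism in degrees at most $2n+1$. Hence $H_k(B,W;\qq)=0$ for $k\le2n$.

Regard $W$ as a subcomplex of $B$. The map $W\to Z$ is a section of $\zeta$ over $W$. The obstructions to extending it over the $2n$-skeleton lie in $H^k(B,W;\pi_{k-1}F)$ with $k\le2n$. The coefficients are untwisted since $B$ is simply connected, and they are rational. So these groups vanish, and cellular approximation completes the proof.
\end{proof}

\begin{theorem}[Existence of formal triangulations]\label{thm:formal}
There is a formal triangulation over $M$ with $V\cong TM$ and $\kappa=[\omega]$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:lift}, the map $(TM,[\omega]):M\to B$ lifts to $Z$. By compactness it lifts to some $Z_N$ with $N\ge3$. Taking sums of $j_N$ gives a map $W\to(Y_1^n)_{hS_n}\to Y_n$. Taking sums of the homotopy in Lemma~\ref{lem:planar} shows that this agrees on $B(C_N\wr S_n)$ with the flat map $BG^\delta\to Y_n$. We thus obtain a map $Z_N\to Y_n$.

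Its composite to $B$ is homotopic to $\zeta$ on each of the two pieces, and it remains to compare the gluings. The homotopy of Lemma~\ref{lem:planar} identifies $\xi$ over $BC_N$ with the flat line bundle. Any two such identifications are homotopic, because $H^1(C_N;\zz)=0$. Hence the bundles on $Z_N$ are isomorphic. The real classes agree because $H^1(C_N\wr S_n;\rr)=0$. Theorem~\ref{thm:BBP}, applied to $M\to Z_N\to Y_n$, gives the result.
\end{proof}

\section{Operations on families}\label{sec:ops}

\subsection{Cut-off}

The first operation replaces a parameter by a function on $M$. Write $\lambda=(\lambda',t)$ with $t\in\rr$, and let $\chi(t,y)$ be smooth on $\rr\times M$. Denote by $\Phi_t^u$ the Hamiltonian flow of $\chi(t,\cdot)$ at time $u$, and put
\[
\Theta(\lambda,y,u)=\big(\lambda',\chi(t,y),\Phi^u_t(y)\big),\qquad
J(t,y,u)=\int_0^u\partial_t\chi\big(t,\Phi_t^v(y)\big)\,dv .
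\]

\begin{lemma}[Cut-off]\label{lem:cut}
Let $C$ be a compact subset of the domain of a family, and let $k>\max_C|K_t|$. Let $E'$ be an open set with $\Theta(E'\times[-k,k])\subset C$, and suppose that
\begin{equation}\label{eq:small}
\sup|d_y\chi|\cdot\max_C|X_{K_t}|\le\tfrac12 .
\end{equation}
Then the equation $u=-K_t(\Theta(\lambda,y,u))$ has a unique solution $u(\lambda,y)\in[-k,k]$ on $E'$. Put $\Xi(\lambda,y)=\Theta(\lambda,y,u(\lambda,y))$. The maps $f\circ\Xi$ are the charts of a family on $E'$, with
\begin{equation}\label{eq:newK}
K'_a=K_a\circ\Xi\quad(a\ne t),\qquad K'_t=-J\big(t,y,u(\lambda,y)\big).
\end{equation}
If $f$ is smooth on a slice where one coordinate of $\lambda'$ is fixed, then so is $f\circ\Xi$.
\end{lemma}
\begin{proof}
The derivative of $K_t\circ\Theta$ in $u$ is $-d_y\chi(X_{K_t})$. By \eqref{eq:small} the equation is a contraction of $[-k,k]$, so $u$ exists and is continuous.

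We construct local inverses of $f\circ\Xi$. Let $h$ be an inverse of $f$ near a point $\Xi(\lambda_0,y_0)$, and consider the equation
\[
\tau=\chi\big(t,h(\lambda',\tau,z)\big).
\]
Since $\Phi_t^u$ preserves $\chi(t,\cdot)$, it is solved by $\tau=\chi(t_0,y_0)$ at $\lambda=\lambda_0$, $z=f(\Xi(\lambda_0,y_0))$. The derivative of the right-hand side in $\tau$ is $d_y\chi(X_{K_t})$. So there is a unique nearby solution $\tau(\lambda,z)$, and it is continuous. By the implicit function theorem, it is smooth on each simplex on which $h$ is smooth. Writing $\hat y=h(\lambda',\tau,z)$, define
\[
h'(\lambda,z)=\Phi_t^{K_t(\lambda',\tau,\hat y)}(\hat y).
\]
Then $h'$ is piecewise smooth for the same triangulation as $h$. Uniqueness of $u$ gives $\Xi(\lambda,h'(\lambda,z))=(\lambda',\tau,\hat y)$, and uniqueness of $\tau$ gives $h'(\lambda,f(\Xi(\lambda,y)))=y$. Thus $h'$ is a local inverse of $f\circ\Xi$. The transition maps are unchanged.

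Let $\varphi(t,y,u)=\Phi_t^u(y)$, and let $d\chi$ be the full differential of $\chi(t,y)$. We have
\[
\varphi^*\omega=\omega+d(u\,d\chi-J\,dt).
\]
Indeed both sides are closed, have the same restriction to $\{u=0\}$, and have the same contraction $d\chi-\partial_t\chi(t,\varphi)\,dt$ with $\partial_u$. Consequently,
\[
\Theta^*(\omega+dK)=\omega+d\Big((u+K_t\circ\Theta)\,d\chi+\sum_{a\neq t}(K_a\circ\Theta)\,d\lambda_a-J\,dt\Big).
\]
The first term in the bracket vanishes at $u=u(\lambda,y)$. Hence $h'^*(\omega+dK')=\omega_0$ on each simplex. This is \eqref{eq:family}, and it also shows that $h'$ is symplectic in $z$. The last assertion follows from Lemma~\ref{lem:family}(iv) and the implicit function theorem.
\end{proof}

\subsection{Slowing down}

The second operation reduces the speed of one parameter, now called $\mu$. Write $\lambda=(\lambda',\mu)$. By the \emph{trajectory} of $(\lambda',y)$ we mean the curve $\mu\mapsto(\lambda',\mu,y(\mu))$, $0\le\mu\le1$, where $\dot y=X_{K_\mu}$ and $y(1)=y$.

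\begin{lemma}[Slowing down]\label{lem:slow}
Consider a family over a Darboux chart of $M$. Let $C$ be a compact set of points $(\lambda',y)$ whose trajectories exist within its domain. For every $\eta>0$ there is a smooth map $\Psi(\lambda,y)=(\lambda,\psi(\lambda,y))$, defined near $[0,1]\times C$, such that the maps $f\circ\Psi$ are the charts of a family with the following properties.
\begin{enumerate}
\item[(i)] The slice $\mu=1$ is unchanged, and the speed of $\mu$ is less than $\eta$.
\item[(ii)] For $a\ne\mu$, if $K_a$ vanishes on the $\eta$-neighbourhood of the trajectory of $(\lambda',y)\in C$, then $K'_a(\lambda',\mu,y)=0$ for all $\mu\in[0,1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $H$ be a mollification of $K_\mu$ in all variables, using the Darboux coordinates. As the radius tends to zero, $X_H\to X_{K_\mu}$ uniformly, while the Lipschitz constants of $X_H$ stay bounded by Lemma~\ref{lem:family}(ii). Let $\psi$ be the flow of $X_H$ from time $1$ to time $\mu$. Its orbits converge to the trajectories, and $(D_y\psi)^{-1}$ stays bounded. Put $J_a=\int_1^\mu(\partial_aH)\circ\Psi\,d\mu$ for $a\ne\mu$. Then
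\[
\Psi^*\omega=\omega-d\Big((H\circ\Psi)\,d\mu+\sum_{a\ne\mu}J_a\,d\lambda_a\Big),
\]
as both sides are closed, have the same restriction to $\{\mu=1\}$, and have the same contraction with $\partial_\mu$. So the maps $f\circ\Psi$ form a family with
\[
K'_\mu=(K_\mu-H)\circ\Psi,\qquad K'_a=K_a\circ\Psi-J_a .
\]
The field $X_{K'_\mu}=(D_y\psi)^{-1}(X_{K_\mu}-X_H)\circ\Psi$ tends to zero, which gives (i). In the situation of (ii), $K_\mu$ is locally independent of $\lambda_a$ near the trajectory, by Lemma~\ref{lem:family}(iii). For a small enough radius, $\partial_aH$ and $K_a$ therefore vanish along the orbit of $\psi$.
\end{proof}

\section{Transitions across collars}\label{sec:collar}

Let $A=\Sigma\times[0,1]$ be a collar of a closed hypersurface, contained in a Darboux chart of $M$. Let $\PP$ and $\PP'$ be PL structures near $A$. A \emph{transition} from $\PP$ to $\PP'$ on $(a,b)\subset[0,1]$ is a PL structure near $A$ which equals $\PP$ near $\Sigma\times[0,a]$ and $\PP'$ near $\Sigma\times[b,1]$.

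We write $\PP\goes\PP'$ if transitions exist on every interval $(a,b)$. This relation is transitive, since an interval can be divided in two. A smooth symplectic immersion into $\rr^{2n}$ is identified with the PL structure that it defines.

\begin{lemma}[Slow transitions]\label{lem:transition}
For each $(a,b)$ there is $\varepsilon>0$ with the following property. If a one-parameter family near $[0,1]\times A$ has speed less than $\varepsilon$ on $[0,1]\times A$, then there is a transition on $(a,b)$ from its slice $t=0$ to its slice $t=1$.
\end{lemma}
\begin{proof}
Let $\chi$ be a function of the collar coordinate with values in $[0,1]$, equal to $0$ near $[0,a]$ and to $1$ near $[b,1]$. Its flow preserves the hypersurfaces $\Sigma\times\{s\}$. So Lemma~\ref{lem:cut} applies on the interior of $A$, with $C=[0,1]\times A$, once the speed is small enough for \eqref{eq:small}. The result is independent of $t$. Where $\chi$ is locally constant it is the slice $t=\chi$.
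\end{proof}

For smooth families no restriction on the speed is needed.

\begin{lemma}[Smooth transitions]\label{lem:smooth}
Suppose that a one-parameter family near $[0,1]\times A$ has a smooth chart $f_t$ defined on its whole domain. Then $f_0\goes f_1$.
\end{lemma}
\begin{proof}
Throughout, $f$, $f'$ and $f_k$ denote smooth symplectic immersions near $A$.

\emph{Step 1: limits.} Suppose that $f\goes f_k$, that $f_k\to f'$ in $C^1$ on a fixed neighbourhood of $A$, and that $f_k^*\alpha_0-f'^*\alpha_0$ is exact there. We claim that $f\goes f'$.

We can write $f_k=f'\circ r_k$, where the $r_k$ are exact symplectic embeddings tending to the inclusion in $C^1$. In Weinstein coordinates about the diagonal, the graph of $r_k$ is the graph of $dF_k$ for a function $F_k$ with $dF_k\to0$ in $C^1$. The graphs of $t\,dF_k$ define a Hamiltonian isotopy whose speed tends to zero. Given an interval, use $f\goes f_k$ on its first half, and Lemma~\ref{lem:transition} with $k$ large on its second half.

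\emph{Step 2: shears.} For an affine function $\ell$ on $\rr^{2n}$ and $g\in C^1(\rr)$, put
\[
\tau_g(z)=z+g'(\ell(z))X_\ell .
\]
This is the time-one map of $g\circ\ell$. It preserves $\ell$, and $\tau_{g_1}\tau_{g_2}=\tau_{g_1+g_2}$. Let $g$ be smooth and let $O\subset M$ be open. Suppose either that $A\subset O$, or that $\ell\circ f<0$ on $A\cap\partial O$ and $g=0$ on $(-\infty,0]$. Let $f'$ equal $\tau_g\circ f$ on $O$ and $f$ elsewhere. We claim that $f\goes f'$.

Choose a $C^1$ piecewise quadratic function $\bar g$ with $\bar g'$ uniformly close to $g'$ near $\ell(f(A))$. In the second case take $\bar g=0$ on $(-\infty,0]$. The maps equal to $\tau_{t(g-\bar g)}\circ f$ on $O$ and to $f$ elsewhere form a family. Indeed, their inverses are smooth on fixed slabs bounded by level sets of $\ell$, and $K_t=-(g-\bar g)\circ\ell\circ f$ on $O$. The speed is as small as we like. At $t=1$ the chart on $O$ is $\tau_{\bar g}^{-1}\circ f'$, and $\tau_{\bar g}$ is PL. So this slice is the PL structure of $f'$, and Lemma~\ref{lem:transition} applies.

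\emph{Step 3: global maps.} Let $\mathcal H$ be the group of compactly supported Hamiltonian diffeomorphisms of $\rr^{2n}$. Then $f\goes\psi\circ f$ for every $\psi\in\mathcal H$.

To see this, approximate the Hamiltonian of $\psi$ on a large ball by polynomials which are piecewise constant in time. Each polynomial is a linear combination of powers of linear functions. By the Lie--Trotter formula, $\psi$ is a $C^1$-limit on compact sets of products of shears, as in \cite{Turaev}. Steps 1 and 2 give the claim.

\emph{Step 4: elementary functions.} As $f$ need not be injective, we must also move its sheets separately. Let $U$ be a relatively compact open neighbourhood of $A$, with $f$ defined near $\overline U$. Call a function $w$ on $\rr^{2n}$ \emph{flat} if $w=\ell\circ\psi$ near $f(\overline U)$, with $\ell$ affine and $\psi\in\mathcal H$. Call a function on $U$ \emph{elementary} if it has the form
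\[
u=1_O\cdot(g\circ w\circ f),
\]
where $w$ is flat, $g$ is smooth and vanishes on $(-\infty,0]$, and $O$ is open with $w\circ f<0$ on $\overline U\cap\partial O$.

Let $\phi_u$ be the time-one map of such a $u$. Let $\varphi$ be a symplectic embedding near $A$ such that the orbits of $\varphi(A)$ under $u$ stay in $U$ up to time one. The map $\psi f\phi_u\varphi$ equals $\tau_g\psi f\varphi$ on $\varphi^{-1}(O)$ and $\psi f\varphi$ elsewhere. So Steps 2 and 3 give
\begin{equation}\label{eq:elem}
f\varphi\goes\psi f\varphi\goes\psi f\phi_u\varphi\goes f\phi_u\varphi .
\end{equation}

\emph{Step 5: every $u\in C_c^\infty(U)$ is a finite sum of elementary functions.} By a partition of unity, it suffices to treat functions supported in a small neighbourhood of a given $y_0\in U$. We may assume that $f(y_0)=0$.

Let $R$ be the ray $q_1\ge0$ of the $q_1$-axis. The preimage of the axis is a one-dimensional manifold, and $f$ is injective on each of its components. So $f$ is injective on the component of $y_0$ in the compact set $\overline U\cap f^{-1}(R)$, and hence on a neighbourhood of that component. In a compact Hausdorff space, a component is the intersection of its open and closed neighbourhoods. We can therefore choose an open set $O\ni y_0$ on which $f$ is injective, such that $f(\overline U\cap\partial O)$ misses $R$. Put
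\[
w_c=q_1+\frac1c-c\,p_1^2-c\sum_{i\ge2}(q_i^2+p_i^2).
\]
The sets $\{w_c\ge0\}$ decrease to $R$ as $c\to\infty$. Fix $c$ so large that $w_c\circ f<0$ on $\overline U\cap\partial O$. The function $w_c$ is flat: it is the composite of $\ell=q_1+1/c$ with the time-one map of
\[
-c\,p_1^3/3-c\,p_1\sum_{i\ge2}(q_i^2+p_i^2),
\]
whose flow is complete and can be cut off outside a large ball.

If $v\in C_c^\infty(\rr^{2n})$ and $t$ is small, then $w_c+tv$ is also flat. It suffices to check this with $\ell$ in place of $w_c$. For $0\le s\le1$, the flow of $\ell+stv$ decreases $p_1$ at a rate at least $1/2$. By integrating along it we find $F_s$ with $dF_s(X_{\ell+stv})=tv$, and $F_s=O(t)$ in $C^1$ on bounded sets. The function $\ell+stv$ is constant along the orbits of the time-dependent Hamiltonian $F_s$. For small $t$ these exist on a large ball up to $s=1$, and cutting off $F_s$ gives the claim.

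Now let $u$ have compact support in $O\cap U\cap\{w_c\circ f>0\}$, which is a neighbourhood of $y_0$. Then $u=1_O\cdot(v\circ f)$ for some $v\in C_c^\infty(\{w_c>0\})$. Take $t>0$ small. Choose $g$ which vanishes on $(-\infty,0]$ and is the identity on the values taken by $w_c$ and $w_c+tv$ on $\supp v$. Then
\[
v=t^{-1}g(w_c+tv)-t^{-1}g(w_c),
\]
so $u$ is a sum of two elementary functions.

\emph{Step 6: conclusion.} Fix $U$ such that the family is defined near $[0,1]\times\overline U$. If $|t'-t|$ is small, uniformly in $t$, then $f_{t'}=f_t\circ\varphi$ near $A$. Here $\varphi$ is the flow of $K$ from time $t'$ to time $t$, with $K$ cut off to have compact support in $U$.

Approximate $K$ by a Hamiltonian which is piecewise constant in time, and apply Step 5 with $f=f_t$. By the Lie--Trotter formula, $\varphi$ is a $C^1$-limit near $A$ of products of maps $\phi_u$, with $u$ elementary and all orbits staying in $U$. All these maps are Hamiltonian, so the exactness required in Step 1 holds. By \eqref{eq:elem} and Step 1 we have $f_t\goes f_{t'}$. Transitivity completes the proof.
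\end{proof}

\section{Construction of the triangulation}\label{sec:main}

\subsection{Systems of families}

Take the formal triangulation of Theorem~\ref{thm:formal}. The Darboux theorem with parameters gives symplectic charts $e_x:(T_xM,0)\to(M,x)$ depending smoothly on $x$. Let $\pi$ be the projection of a tubular neighbourhood of $M\subset\rr^m$ onto $M$. Pulling back by $(\theta,y)\mapsto e_{\pi(\theta)}^{-1}(y)$ gives a PL atlas near the diagonal $\{(y,y):y\in M\}$ in $\rr^m\times M$.

Choose a neighbourhood which retracts onto the diagonal and has discs as fibres. Since $\kappa=[\omega]$, the form $\varpi-\omega$ is exact there. Lemma~\ref{lem:family}(i) then gives a family $\mathcal F$ with parameter $\theta\in\rr^m$.

If $K$ vanished near the diagonal, then by Lemma~\ref{lem:family}(iii) the maps $y\mapsto f(y,y)$ would be a PL structure on $M$. We shall achieve this outside small holes. To fill the holes later, we carry along two local deformations. The first, with parameter $\mu$, makes the charts smooth. The second, with parameter $\nu$, makes them independent of $\theta$.

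Fix $x\in M$. Near $(x,x)$, the family $\mathcal F$ has a chart with inverse
\[
h(\theta,z)=e_{\pi(\theta)}\big(L(\theta)g(\theta)z+b(\theta)\big),
\]
where $g$ is a product of cone maps as in \eqref{eq:model}. Let $h(x,z_0)=x$. Each $\Gamma_\fan$ is a connected manifold. So for $\theta$ near $x$ there is a smooth homotopy $g_\mu(\theta)$ of products of cone maps, on fixed fans, with $g_0=\mathrm{id}$ and $g_1=g$. Put
\[
h(\mu,\theta,z)=e_{\pi(\theta)}\Big(L(\theta)\big(g_\mu(\theta)z-g_\mu(x)z_0+g(x)z_0\big)+b(\theta)\Big).
\]
This is smooth at $\mu=0$, and $h(\mu,x,z_0)=x$ for all $\mu$. It therefore defines a single chart near $[0,1]\times\{(x,x)\}$. By Lemma~\ref{lem:family}(i), on a product of balls it is a family whose slice $\mu=1$ is $\mathcal F$.

The trajectory of $(x,x)$ is constant, so nearby trajectories exist. Hence, for some $r_x\in(0,1/4)$, Lemma~\ref{lem:slow} applies to the compact set $\OO_x(4)$, where
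\[
\OO_x(s)=\{(\theta,y)\in\rr^m\times M:\ |\theta-x|\le sr_x,\ |y-x|\le sr_x\}.
\]
Choose a finite set $I\subset M$ such that the open balls of radius $r_x$ about the points $x\in I$ cover $M$. Put
\[
\rho=\min_{x\in I}r_x,\qquad s_0=\frac1{2m+2},\qquad \varepsilon_0=s_0\rho .
\]
For each $x\in I$, use Lemma~\ref{lem:slow} to make the speed of $\mu$ less than $\varepsilon_0$. Then pull back by $\theta\mapsto x+c(\nu)(\theta-x)$, where $c:\rr\to[0,1]$ is smooth, vanishes near $0$, and has $c(1)=1$. The result is a system of size $4$ and speed less than $\varepsilon_0$, in the following sense.

\begin{definition}[System]
A \emph{system} of size $s$ consists of families $\mathcal E_x$, $x\in I$, with parameters $(\mu,\nu,\theta)$, defined near $[0,1]^2\times\OO_x(s)$, such that:
\begin{itemize}
\item their slices $(\mu,\nu)=(1,1)$ agree near the intersections of the sets $\OO_x(s)$;
\item each $\mathcal E_x$ has a chart on its whole domain which is smooth on the slice $\mu=0$;
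\item the functions $K_{\theta_1},\dots,K_{\theta_m}$ vanish for $\nu$ near $0$.
\end{itemize}
Its \emph{speed} is the largest speed of $\mu$ on the sets $[0,1]^2\times\OO_x(s)$.
\end{definition}

For a compact set $C\subset\rr^m\times M$, define
\[
C^\varepsilon=\{(\theta,y):(\theta,y')\in C\text{ for some }y'\text{ with }|y-y'|\le\varepsilon\},\qquad
\tr C=\{y:(y,y)\in C\}.
\]
We say that $K_a$ is \emph{supported in} $C$ if, in every $\mathcal E_x$ and for all $\mu$ and $\nu$, it vanishes when $(\theta,y)\notin C$.

Consider a system of speed less than $\varepsilon\le\varepsilon_0$. Its trajectories have length less than $\varepsilon$. So Lemma~\ref{lem:slow} gives a new system, smaller in size by $s_0$, with arbitrarily small speed. If $K_{\theta_i}$ was supported in $C$, we may arrange that it is now supported in any prescribed compact neighbourhood of $C^\varepsilon$. We call this \emph{slowing down the system}.

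\subsection{Elimination of parameters}

Call a subset of $M$ \emph{fine} if it is covered by finitely many pairwise disjoint compact sets of diameter less than $\rho$.

\begin{lemma}[Elimination]\label{lem:elim}
For $j=0,\dots,m$ there exist a compact set $C$, a number $\varepsilon\in(0,\varepsilon_0]$, and a system of size $4-2js_0$ and speed less than $\varepsilon$, such that $K_{\theta_1},\dots,K_{\theta_j}$ are supported in $C$ and $\tr(C^\varepsilon)$ is fine.
\end{lemma}
\begin{proof}
For $j=0$ take $C=\emptyset$. Assume the statement for $j-1$. Choose disjoint compact sets $D_k\subset M$ of diameter less than $\rho$ whose interiors cover $\tr(C^\varepsilon)$. By compactness, there are a compact neighbourhood $C_1$ of $C^\varepsilon$ and a number $0<\delta<\min(\varepsilon,\rho/8)$ such that
\begin{equation}\label{eq:delta}
\tr(C_1^\delta)\subset\bigcup_kD_k,\qquad
\operatorname{diam}D_k+8\delta<\rho,\qquad
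\operatorname{dist}(D_k,D_l)>4\delta\quad(k\ne l).
\end{equation}
Slow down the system so that its speed is less than $\delta/2$ and $K_{\theta_1},\dots,K_{\theta_{j-1}}$ are supported in a compact subset of the interior of $C_1$.

Let $\beta_1,\dots,\beta_r$ be a smooth partition of unity on $M$, where $\supp\beta_a$ lies in the interior of a compact set $R_a$ of diameter at most $2\delta$. Extend the indices periodically. Let $\vartheta:\rr\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. For a large integer $N$, put $\chi=0$ for $t\le0$, and for $a=1,2,\dots$ put
\[
\chi(t,y)=\frac1N\Big(\sum_{0<b<a}\beta_b(y)+\vartheta(rNt-a+1)\beta_a(y)\Big),\qquad\frac{a-1}{rN}\le t\le\frac a{rN}.
\]
Let $I_a$ be the closed middle third of this interval. The function $\chi$ is smooth. The $\beta_b$ sum to one over each period, so for $t\geq 0$ the difference $\chi-t$ and its first two $y$-derivatives are $O(1/N)$. Moreover, $\partial_t\chi$ vanishes unless $t\in I_a$ and $y\in\supp\beta_a$ for some $a$.

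For large $N$, Lemma~\ref{lem:cut} applies to every $\mathcal E_x$ with $t=\theta_j$, at the cost of reducing the size by $s_0$. The map $\Xi$ is within $O(1/N)$ of the identity. The construction commutes with taking slices in $(\mu,\nu)$, and $u=0$ for $\nu$ near $0$. So the result is again a system.

By \eqref{eq:newK}, for large $N$ the functions $K'_{\theta_1},\dots,K'_{\theta_{j-1}}$ are supported in $C_1$, and $K'_{\theta_j}$ is supported in
\[
C_2=\bigcup_a\{(\theta,y):\ \theta_j\in I_a,\ y\in R_a\}.
\]
Here we restrict $\theta$ to a large ball, so that the union is finite and compact.

We next bound the speed. The solution $u$ is the fixed point of a uniform contraction, so it is Lipschitz in $y$ uniformly in $N$. In local coordinates, $\Xi$ therefore differs from the identity by a map whose Lipschitz constant in $y$ is $O(1/N)$. Since $K_\mu$ is Lipschitz with a continuous $y$-derivative, the field of $K'_\mu=K_\mu\circ\Xi$ converges uniformly to $X_{K_\mu}$. So the speed is less than $\delta$ for large $N$.

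Finally, $\tr(C_2^\delta)$ is covered by the compact sets
\[
\{y\in M:\ y_j\in I_a,\ \operatorname{dist}(y,R_a)\le\delta\}.
\]
These have diameter at most $4\delta$, and they are pairwise disjoint because the $I_a$ are. By \eqref{eq:delta}, each of them meets at most one $D_k$, and adjoining to $D_k$ all those that meet it leaves the diameter below $\rho$. So the statement holds for $j$, with $C_1\cup C_2$ and $\delta$ in place of $C$ and $\varepsilon$.
\end{proof}

\subsection{Main result}

\begin{theorem}[Symplectic triangulation]\label{thm:main}
Every closed symplectic manifold has a PL structure, and hence a symplectic triangulation.
\end{theorem}
\begin{proof}
We may assume that $M$ is connected. Apply Lemma~\ref{lem:elim} with $j=m$. Since $\tr(C^\varepsilon)$ is fine, it lies in the interior of a union of disjoint compact domains $Q_k$, with smooth boundary and diameter less than $\rho$. Choose collars $A_k=\partial Q_k\times[0,1]\subset Q_k$ which miss $\tr(C^\varepsilon)$, with $\partial Q_k$ at coordinate $1$. Then choose a compact neighbourhood $C_1$ of $C^\varepsilon$ with $\tr C_1\subset\bigcup_k(Q_k\setminus A_k)$.

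Slow down the system once more. We arrange that all $K_{\theta_i}$ are supported in $C_1$, and that the speed is below the bound of Lemma~\ref{lem:transition} for the interval $(1/2,3/4)$ on every $A_k$. The size is still greater than $3$.

For $y\notin\tr C_1$, all $K_{\theta_i}$ vanish near $(y,y)$. By Lemma~\ref{lem:family}(iii), the families are locally independent of $\theta$ there. The slices $(\mu,\nu)=(1,1)$ agree on overlaps, so restricting them to the diagonal defines a PL structure $\PP$ on $M\setminus\tr C_1$.

It remains to fill each $Q_k$. As its diameter is less than $\rho$, it lies within distance $2r_x$ of some $x\in I$. Let $f$ be the global chart of $\mathcal E_x$, and put
\[
f_{\mu,\nu}(y)=f(\mu,\nu,y,y).
\]
Near $[0,1]^2\times A_k$ this is the chart of a family with parameters $(\mu,\nu)$, and $f_{1,1}$ defines $\PP$.

For $\nu$ near $0$, the chart $f$ is independent of $\theta$ throughout its domain. So $f_{0,0}$ is a smooth symplectic immersion near the whole of $Q_k$. The chart $f_{0,\nu}$ is smooth, so Lemma~\ref{lem:smooth} gives a transition from $f_{0,0}$ to $f_{0,1}$ on $(1/4,1/2)$. The family $f_{\mu,1}$ is slow, so Lemma~\ref{lem:transition} gives a transition from $f_{0,1}$ to $f_{1,1}$ on $(1/2,3/4)$.

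Use $f_{0,0}$ on $Q_k\setminus A_k$, the two transitions on the two halves of $A_k$, and $\PP$ outside the domains $Q_k$. These agree near the common boundaries, so they define a PL structure on $M$. Lemma~\ref{lem:atlas} completes the proof.
\end{proof}

\begin{remark}
The charts of the PL structure are PL homeomorphisms, defined locally on $|\mathcal T|$, which take the piecewise constant form to $\omega_0$. The triangulation therefore satisfies the PL Darboux property of \cite{BD}.
\end{remark}

\section{Conclusion}\label{sec:concl}

We have shown that every closed symplectic manifold can be triangulated, smoothly on closed simplices, so that its symplectic form becomes piecewise constant. The proof reduces the problem to a lifting problem in homotopy theory, which is solved by flat linear bundles together with products of planar cone maps.

Compactness was used twice: to pass to a finite stage $Z_N$, and to eliminate parameters uniformly. We have not treated open manifolds or the uniqueness of the triangulation. The argument also gives no bound on the number of simplices, and explicit triangulations, for instance of complex projective spaces, remain to be found.

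\end{document}
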